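\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\env}{env}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OX}{\overline{X}}
\newcommand{\OM}{\overline{M}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\TN}{\widetilde{\nabla}}

\begin{document}

\title[Unique continuation from conformal infinity]
{Unique continuation from conformal infinity, with applications to the inverse problem on stationary anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

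\begin{abstract}
The Klein--Gordon equation is studied on smooth stationary asymptotically anti-de Sitter spacetimes, for every mass above the Breitenlohner--Freedman bound. A normalizable solution whose boundary value vanishes on an open subset of conformal infinity, however small, is shown to vanish on the timelike envelope of that set. This is used to prove that the response to boundary sources, measured for all time on an arbitrarily small spatial patch, determines the spacetime up to a conformal diffeomorphism. Outside an explicit finite set of masses it determines the metric. No analyticity, field equation, convexity or nontrapping condition is assumed, and both rotation and horizons are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Holography on an asymptotically anti-de Sitter (aAdS) spacetime rests on the expectation that measurements at conformal infinity determine the fields in the interior, as well as the interior itself. This paper examines that expectation on stationary spacetimes. The metrics in question live on $\RR \times X$, where $X$ is the interior of a manifold with boundary of dimension $n\geq 2$, and have the form
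\begin{equation} \label{eq:metric}
g = \rho^{-2}\bar g, \qquad \bar g = -(dt + A)^2 + h.
\end{equation}
Here $\rho$ is a boundary defining function, $A$ is a one-form and $h$ is a Riemannian metric, all independent of $t$. The field solves
\begin{equation} \label{eq:KG}
(\Box_g - m^2)\phi = 0, \qquad m^2 = \nu^2 - n^2/4, \quad \nu > 0.
\end{equation}

Near the boundary, solutions behave like $\rho^{n/2-\nu}$ or $\rho^{n/2+\nu}$. The coefficient of the first power is the source. Where the source vanishes the solution is called normalizable, and the coefficient of the second power is its boundary value. The Dirichlet-to-Neumann map $\Lambda$ sends a source to the boundary value of the corresponding forward solution. Two problems arise. The first, known in physics as causal wedge reconstruction, asks where a normalizable solution is determined by its boundary value on a given open set. The second is the aAdS form of the inverse problems of Gel'fand and Calder\'on, and asks whether $\Lambda$ determines $g$.

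Theorem \ref{theo:UC} answers the first question. If the boundary value vanishes on an open set $O \subseteq \RR\times \partial X$, then the solution vanishes near $O$, and along every timelike curve which can be deformed into $O$ through timelike curves with fixed endpoints. There is no condition on the size or shape of $O$. When $A = 0$ and $O = (a,b)\times \Gamma$, the region obtained is the entire causal wedge of $O$.

The second question is answered in Section \ref{sect:inverse}. Let $\Gamma \subseteq \partial X$ be any nonempty connected open set. Suppose that the boundary metric is known on $\RR\times\Gamma$, and that for each source supported there, the response is recorded on $\Gamma$ after the source has been switched off. Theorem \ref{theo:conformal} shows that these data determine the manifold and the metric $\bar g$, for every $\nu>0$. Theorem \ref{theo:isometry} shows that they also determine $g$ unless
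\begin{equation} \label{eq:exceptional}
m^2 \in \{ (n-1)k(n-k)/4 : k = 1,\ldots,n+1\}.
\end{equation}
The two nonpositive values in \eqref{eq:exceptional} are covered as well if $\partial X$ is compact and a mild volume growth condition holds. The manifold need not be compact. In particular, the results apply to the exterior of a Schwarzschild--AdS black hole, and of a Kerr--AdS black hole satisfying the strict Hawking--Reall bound.

The starting point is the approach of Gannot \cite{gannot}, which builds on Warnick \cite{warnick}. The equation is regarded as a Bessel equation in the normal direction, the Bessel operator is factored into twisted derivatives, and the analysis at the boundary is reduced to a model by dilations. In \cite{gannot} this is done for elliptic boundary value problems. Here the factorization supplies the boundary traces and a conserved energy which can be computed from $\Lambda$. Dilations reduce a Carleman estimate at conformal infinity to a compact family of interior estimates. The other main ingredient is Lemma \ref{lem:point}, which recognizes the wave emitted by an interior point from support properties alone. This step does not use time reversal symmetry, so it applies to rotating spacetimes.

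Unique continuation from the conformal boundary was studied by Holzegel--Shao \cite{HS1,HS2} and Chatzikaleas--Shao \cite{CS}. Those works allow time-dependent coefficients but impose a null convexity condition on $O$, which in particular excludes small sets. Without it, uniqueness can fail for suitable complex time-dependent potentials \cite{GS}. On exact AdS there are explicit reconstruction formulas \cite{HKLL}. The role of unique continuation in the corresponding quantum statements is explained in \cite{DW}, and in the real analytic setting in \cite{SW}. For smooth time-independent operators, the sharp interior theorem is due to Tataru \cite{tataru}; see also \cite{hormander,RZ}. It is used below, but it does not apply at conformal infinity, where the potential has a critical singularity. The passage from a hyperbolic to an elliptic equation in Section \ref{subsect:localUC} is Robbiano's \cite{robbiano}. Power weights at infinity were used by Mazzeo \cite{mazzeo}, and Carleman estimates at a degenerate boundary also appear in work on the fractional Laplacian \cite{RS}.

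For the inverse problem, the closest result is that of Enciso--Uhlmann--Wrochna \cite{EUW}. Without assuming stationarity, and outside a countable set of masses, they recover the Taylor series of the metric at the boundary, with consequences for analytic and Einstein metrics. The Riemannian counterpart is \cite{JS}. S\'a Barreto \cite{sabarreto} recovers an asymptotically hyperbolic metric from scattering data at all energies, which amounts to varying $\nu$, whereas here the mass is fixed. When the boundary is at a finite distance, the static problem was solved by the boundary control method of Belishev and Belishev--Kurylev \cite{belishev,BK,KKL}, and the stationary problem in a bounded domain by Eskin \cite{eskin}. Section \ref{subsect:transfer} follows the boundary control method in computing inner products from boundary data and in deducing density from unique continuation. Labelling points by arrival times of light goes back to \cite{KKL,EH,HU}, and the continuation of germs in Section \ref{subsect:global} is modelled on \cite{LU}.

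The Killing field is assumed to be timelike throughout, so ergoregions are not treated. The inverse problem is considered only with data for all time. For the masses \eqref{eq:exceptional} which are not covered by Theorem \ref{theo:isometry}, uniqueness of the conformal factor is left open.

\section{Preliminaries}

\subsection{Stationary aAdS metrics}

Let $\OX = X\cup \partial X$ be a connected manifold of dimension $n \geq 2$ with nonempty boundary. Set $M = \RR\times X$ and $\OM = \RR \times \OX$. Points of $\OM$ are written $p = (t,z)$, or $p = (t(p),z(p))$.

\begin{defi} \label{defi:aads}
A metric \eqref{eq:metric} is called stationary aAdS if $\rho,A,h$ are smooth on $\OX$ and the following hold.
\begin{enumerate} \itemsep4pt
\item $\rho > 0$ on $X$, while $\rho = 0$ and $|d\rho|_h = 1$ on $\partial X$.
\item $(\OX,h)$ is a complete metric space, and $\sup |A|_h < 1$.
\end{enumerate}
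\end{defi}

The normalization in \eqref{eq:metric} is $\rho^{-2} = -g(\partial_t,\partial_t)$. The second condition ensures that the slices $\{t = \mathrm{const}\}$ are Cauchy surfaces.

\begin{example}
For global AdS, $\OX$ is a hemisphere. For the exterior of a Schwarzschild--AdS black hole, the horizon is an infinite end of $(\OX,h)$. The same holds for Kerr--AdS when $\partial_t$ is the horizon generator and this field is timelike up to and including the conformal boundary \cite{HR}.
\end{example}

\subsection{Causal structure} \label{subsect:causal}

The function $F(z,v) = |v|_h - A(v)$ is a Finsler metric comparable to $|v|_h$. Let $d(z,z')$ be the infimum of the $F$-lengths of paths from $z$ to $z'$, and let
\[
R(z,z') = d(z,z') + d(z',z)
\]
be the round trip time. Thus $R$ is a metric comparable to $\dist_h$. For $p = (t,z)$ and $y \in \OX$, define the arrival times
\[
\tau^+(p,y) = t + d(z,y), \qquad \tau^-(p,y) = t - d(y,z).
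\]
The causal future and past of $p$ are $J^\pm(p) = \{(s,y) : \pm s \geq \pm\tau^\pm(p,y)\}$. The sets $I^\pm(p)$ are defined by strict inequalities. For compact $K \subseteq \OM$, let $J(K)$ be the union of $J^+(p)\cup J^-(p)$ over $p \in K$. It meets each bounded time slab in a compact set. Points outside $J(p)$ are spacelike to $p$.

A timelike curve is the graph of a smooth path $c(t)$ in $\OX$ with $F(c,\dot c) < 1$. Let $O$ be an open subset of either $\RR\times\partial X$ or $M$. Its \emph{timelike envelope} $\env(O)$ is the set of points of $M$ lying on a compact timelike curve which can be smoothly deformed into $O$, through timelike curves in $\OM$ with fixed endpoints.

\begin{lem} \label{lem:envelope}
The following hold.
\begin{enumerate} \itemsep4pt
\item Suppose that $[a,b]\times\{y\} \subseteq O$. Let $c$ be a smooth path from $y$ to $z \in X$, with $F$-length $\ell_+$, whose reverse has $F$-length $\ell_-$. Then $(t,z) \in \env(O)$ for $a + \ell_+ < t < b - \ell_-$, and the deformation can be taken inside $\RR\times c$.
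\item For each compact $K \subseteq \OX$ there is $r_0>0$ with the following property. Let $c_0 : [a,b] \to \OX$ be smooth, with $c_0(a) \in K$, $b-a<r_0$ and $F(c_0,\dot c_0) \leq 1/2$. If the graph of $c_0$ over $(a,b)$ lies in $O$, then
\[
I^+(a,c_0(a)) \cap I^-(b,c_0(b)) \cap M \subseteq \env(O).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) There is a timelike curve which leaves $(a,y)$, follows $c$ to $(t,z)$, and returns along $c$ to $(b,y)$. Deform it by stopping at an intermediate point of $c$ and waiting there until the original curve returns. The corners may be rounded because all inequalities are strict.

(2) Fix $q$ in the intersection. After shrinking $[a,b]$, the closed graph of $c_0$ lies in $O$. Let $c_1$ give a timelike curve through $q$ with the same endpoints. For small $r_0$, both paths lie in a convex coordinate chart. Set $c_s = (1-s)c_0 + sc_1$. Since $F$ is convex in $v$ and Lipschitz in $z$,
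\[
F(c_s,\dot c_s) \leq (1-s)(\tfrac12 + Cr_0) + s\big(F(c_1,\dot c_1) + C(1-s)r_0\big) < 1
\]
when $r_0$ is small.
\end{proof}

Points near the line $\RR\times\{y\}$ can be located by radar. Define
\[
\Theta^\pm(p) = \big(\tau^-(p,y),\, \tau^+(p,y),\, d_y\tau^\pm(p,y)\big).
\]
If $y \in \partial X$, then $d_y$ is the differential along $\partial X$. In that case $z = (x,y')$ denotes boundary normal coordinates centered at $y$, in which $h$ is Euclidean at the origin.

\begin{lem} \label{lem:radar}
For $r_0$ small, let
\[
\mathcal{U} = \{p : 0 < R(y,z(p)) < r_0\} \ \text{ if } y \in X, \qquad \mathcal{U} = \{|y'| < x < r_0\} \ \text{ if } y\in\partial X.
\]
For $p \in \mathcal U$, the functions $\tau^\pm$ are smooth near $(p,y)$, and $d_p\tau^+, d_p\tau^-$ are linearly independent null covectors. Each $\Theta^\pm$ is a diffeomorphism from $\mathcal{U}$ onto its image. If $y \in \partial X$, the image is open in $\RR^2\times T_y^*\partial X$. If $y \in X$, the image is
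\[
\{(a,b,\eta) : 0 < b-a < r_0,\ dt - \eta \text{ is null over } y\},
\]
and $r_0$ is uniform for $y$ in a compact subset of $X$.
\end{lem}
\begin{proof}
First let $y\in X$. Nearby points are joined in each direction by a unique minimizing $F$-geodesic, and $d$ is smooth off the diagonal. If $v$ is the $h$-unit tangent of the geodesic, the first variation formula gives the differential of $d$ as $v^\flat - A$ at the final point and $A - v^\flat$ at the initial point. Hence $d_p\tau^\pm$ are null, and $d_y\tau^\pm$ records the direction of the relevant geodesic at $y$. Moreover,
\[
d_p(\tau^+ - \tau^-) = d_zR(y,z) = (v_1 - v_2)^\flat,
\]
where $v_1, v_2$ are the tangents at $z$ of the outgoing and returning geodesics. As $z\to y$, one has $v_1 + v_2 \to 0$. Thus $R(y,\cdot)$ has positive radial derivative in both forward and backward geodesic polar coordinates, which proves the claims.

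If $y \in \partial X$, extend $h$ and $A$ across the boundary. The short geodesics of the extension which join $z(p)$ to boundary points near $y$ are almost straight and transversal to $\partial X$. They therefore remain in $\OX$ and compute $d$. It remains to note that an inward (or outward) unit vector depends smoothly on its tangential part.
\end{proof}

\subsection{Reduction to a Bessel operator} \label{subsect:bessel}

The substitution $u = \rho^{(1-n)/2}\phi$ turns \eqref{eq:KG} into $Pu=0$, where
\begin{equation} \label{eq:V}
P = -\Box_{\bar g} + V, \qquad V = \rho^{(n-1)/2}\Delta_h \rho^{(1-n)/2} + m^2\rho^{-2}.
\end{equation}
Here $\Box$ and $\Delta$ both denote $\operatorname{div}\operatorname{grad}$. The function $\rho^2V$ is smooth on $\OX$ and equals $\nu^2-1/4$ on $\partial X$. The operator $P$ is formally symmetric for $dt\, d\mathrm{vol}_h$, and
\[
P = \kappa\partial_t^2 + B\partial_t - \Delta_h + V, \qquad \kappa = 1-|A|_h^2, \quad B = 2\langle A,\nabla\cdot\rangle + \operatorname{div}A.
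\]
Note that $B$ is skew-symmetric.

The singularity of $V$ can be absorbed into a twisted derivative. One has $V - \rho^{-1/2-\nu}\Delta_h\rho^{1/2+\nu} = (1+2\nu)b/\rho$ for some $b \in C^\infty(\OX)$. With $w = \rho^{1/2+\nu}e^{b\rho}$ and $\TN = w\nabla w^{-1}$, it follows that
\begin{equation} \label{eq:factor}
-\Delta_h + V = \TN^*\TN + V_0, \qquad V_0 \in C^\infty(\OX).
\end{equation}
Since $\nu>0$, Hardy's inequality shows that $\|\TN u\|_{L^2} + \|u\|_{L^2}$ is equivalent to the $H^1$ norm for $u \in H^1_0(X)$ supported in a fixed compact subset of $\OX$; see \cite[Lemma 4.3]{gannot}.

Over a relatively compact part of $\partial X$, let $(x,y)$ be boundary normal coordinates for $h$. Replacing $t$ by $t + \int_0^x A(\partial_x)\,dx$ removes the $dx$ component of $A$. This does not change $t$ on the boundary, and $|A|_h<1$ persists for small $x$. Conjugate $P$ by a smooth factor, equal to one at $x=0$, so that the measure becomes $dx\,dt\,dS$. Then
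\begin{equation} \label{eq:normalform}
\begin{gathered}
P = -x^{-1/2-\nu}\partial_x\, x^{1+2\nu}\,\partial_x\, x^{-1/2-\nu} + x^{-1}L(x), \\
L(x) = e(x,y) - x\Box_x.
\end{gathered}
\end{equation}
The first term of $P$ is the Bessel operator $-\partial_x^2 + (\nu^2-1/4)x^{-2}$, and $e$ is smooth. The operator $\Box_x$ acts in $(t,y)$, has smooth coefficients independent of $t$, and has the principal part of the wave operator on the level set of $x$. Calculations near the boundary are made in this normal form.

\section{Solution spaces and boundary values}

Solutions are taken to be real valued. For $\omega \in C_c^\infty(\RR)$, convolution in time is written $\omega * u$. Since $P$ is elliptic on covectors annihilating $\partial_t$, the function $\omega*u$ is smooth in the interior whenever $u$ is a distributional solution.

\subsection{Weighted traces}

A function on an open subset of $\OM$ is called \emph{normalizable} if it is locally $H^1$ up to the boundary and has zero trace there. For $0<\nu<1$ this is the Dirichlet condition $\gamma_-u=0$ of \cite{gannot}, and the trace $\gamma$ below is $(2\nu)^{-1}\gamma_+$.

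\begin{lem} \label{lem:trace}
Let $u$ be a normalizable solution of $Pu=0$ near a boundary point, and let $v = x^{-1/2-\nu}u$.
\begin{enumerate} \itemsep4pt
\item For some $s$, the limit $\gamma u = \lim_{x\to0}v(x,\cdot)$ exists in $H^{-s}_{\mathrm{loc}}$, and $\partial_xv$ is bounded in that space.
\item Suppose that every $\partial_t^iu$ is normalizable. Then the limit exists in $C^\infty$, and each local $C^k$ norm of $\gamma u$ is bounded by the local $H^1$ norms of finitely many $\partial_t^i u$. Near an open set on which $\gamma u=0$, the function $u$ is smooth up to the boundary and vanishes there to infinite order.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:normalform}, $\partial_x(x^{1+2\nu}\partial_xv) = x^{2\nu}L(x)v$. Normalizability gives $v = O(x^{-\nu})$ in $L^2_{\mathrm{loc}}$. Suppose that $v = O(x^\alpha)$ in $H^s_{\mathrm{loc}}$, where $\alpha\geq-\nu$. Integrating the equation gives
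\[
\partial_xv = c_0x^{-1-2\nu} + O(x^\alpha) \quad\text{in } H^{s-2}_{\mathrm{loc}}.
\]
The constant of integration $c_0$ vanishes, since otherwise $v$ would be of size $x^{-2\nu}$. Thus
\begin{equation} \label{eq:bootstrap}
v = O(x^\alpha) \text{ in } H^s_{\mathrm{loc}} \quad\Longrightarrow\quad \partial_xv = O(x^\alpha) \text{ in } H^{s-2}_{\mathrm{loc}}.
\end{equation}
Finitely many applications of \eqref{eq:bootstrap} and integration show that $v$, and then $\partial_x v$, is bounded.

(2) Move the terms of $P$ containing $\partial_t$ to the right hand side. The remaining operator is coercive on $H^1_0$ modulo $L^2$ by \eqref{eq:factor}. Difference quotients in $y$ preserve $H^1_0$ and commute with the Bessel operator, while $x^{-1}$ maps $H^1_0$ to $L^2$. The usual induction, as in \cite[Theorem 5.3]{gannot}, shows that all $\partial_t^i\partial_y^\beta u$ are normalizable, with estimates. The argument in (1) can therefore be started at any $s$. If $\gamma u=0$, then \eqref{eq:bootstrap} gives $v,\partial_xv = O(x^N)$ in every $H^s_{\mathrm{loc}}$ and for every $N$. Higher derivatives in $x$ are obtained from the equation.
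\end{proof}

\subsection{Finite energy solutions}

Let $\Sol$ be the space of solutions $u \in C(\RR;H^1_0(X))\cap C^1(\RR;L^2(X))$ whose Cauchy data have compact support in $\OX$. It is normed by $\|u\| = \|(u(0),u_t(0))\|_{H^1\times L^2}$. The elements with data supported in a compact set $K$ form a Hilbert space $\Sol_K$. Supports of solutions are always taken in $\OM$. The following is standard (cf.\ \cite{vasy,warnick}), and the proof is recalled in Appendix \ref{appendix}.

\begin{prop} \label{prop:wellposed}
Compactly supported data in $H^1_0\times L^2$ determine a unique element of $\Sol$. If $\psi \in L^2(M)$ has compact support in $\OM$, then $Pu=\psi$ has unique forward and backward solutions $E_\pm\psi$ of finite energy. The difference $E\psi = E_+\psi - E_-\psi$ lies in $\Sol$, and $\supp E\psi \subseteq J(\supp\psi)$. For $\psi$ supported in a fixed compact set,
\begin{equation} \label{eq:Ebound}
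\|E\psi\| \leq C\|\psi\|_{L^2}, \qquad \|E(\omega*\psi)\| \leq C_\omega\|\psi\|_{L^2(\RR;H^{-1})}.
\end{equation}
\end{prop}

The symplectic form and the energy,
\[
\sigma(u,v) = \int_X \kappa(u_tv - uv_t) + (Bu)v, \qquad \mathcal{E}(u) = \int_X \kappa u_t^2 + |\TN u|^2 + V_0u^2,
\]
are conserved on $\Sol$. Integration by parts gives
\begin{equation} \label{eq:sigma}
\sigma(E\psi,u) = \langle\psi,u\rangle_M, \qquad \mathcal{E}(u) = \sigma(u,\partial_tu) \ \text{ if } \partial_t u \in \Sol.
\end{equation}
If $\chi\in C^\infty(\OM)$ equals $0$ for $t\ll0$ and $1$ for $t\gg0$, then uniqueness implies
\begin{equation} \label{eq:cut}
u = E[P,\chi]u, \qquad u\in\Sol.
\end{equation}
Let $\Sol^\infty$ consist of those $u$ with $\partial_t^iu\in\Sol$ for all $i$. It contains all solutions with data in $C_c^\infty(X)$. Its elements are smooth on $M$, and by Lemma \ref{lem:trace} they extend continuously by zero to $\partial M$.

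\subsection{Boundary sources} \label{subsect:sources}

Let $f\in C_c^\infty(\RR\times\partial X)$. The Bessel operator maps $x^{1/2-\nu+i}$ to $-i(i-2\nu)x^{-3/2-\nu+i}$, and $x^{1/2+\nu}\log x$ to $-2\nu x^{\nu-3/2}$. Solving term by term produces a finite sum
\[
\mathcal{K}f = \chi(x)\sum_{i} x^{1/2-\nu+i}(a_i + b_i\log x), \qquad a_0 = f,
\]
such that $\psi_f := P\mathcal{K}f$ is $O(x^{\nu+1})$. Here $\chi$ is a cutoff equal to one near $0$, and $b_i=0$ unless $2\nu$ is an integer and $i\geq2\nu$. The coefficients are obtained by applying differential operators independent of $t$ to $f$.

The forward solution with source $f$ is $\mathcal{K}f - E_+\psi_f$. By uniqueness it does not depend on the choices made. It is normalizable away from $\supp f$, and $\Lambda f$ is defined there as its trace. Conventions for the Dirichlet-to-Neumann map which differ by local terms all agree on this set. At times later than $\supp f$, the forward solution coincides with
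\[
u^f := -E\psi_f \in \Sol^\infty,
\]
so that $\Lambda f = \gamma u^f$ at those times. Shrinking the support of $\chi$ shows that $\supp u^f\subseteq J(\supp f)$.

Let $u$ be a normalizable solution on $\OM$. Green's formula on $\{x>\varepsilon\}$ and Lemma \ref{lem:trace} give
\begin{equation} \label{eq:green}
\langle u,\psi_f\rangle_M = \lim_{\varepsilon\to0}\int_{x=\varepsilon} (u\,\partial_x\mathcal{K}f - \mathcal{K}f\,\partial_xu) = -2\nu\langle\gamma u,f\rangle_{\partial M}.
\end{equation}
In particular,
\begin{equation} \label{eq:duality}
\sigma(u^f,u) = 2\nu\langle f,\gamma u\rangle_{\partial M}, \qquad u\in\Sol.
\end{equation}

\subsection{Point sources}

Let $k_0 = \lfloor n/2\rfloor+1$, and let $\Sol'$ be the space of distributions
\[
u = \sum_{i=0}^{k_0}\partial_t^iv_i, \qquad v_i\in\Sol.
\]
Then $\omega*u\in\Sol^\infty$. By the equation, the Cauchy data of $u$ at any time lie in $H^{1-k_0}_{\mathrm{loc}}\times H^{-k_0}_{\mathrm{loc}}$. Letting $\omega$ tend to the delta function extends $\gamma$ to $\Sol'$, and $\sigma$ to $\Sol'\times\Sol^\infty$. For $p\in M$, define the distribution $G_p$ by $\langle G_p,\psi\rangle = -(E\psi)(p)$. It is a solution supported in $J(p)$.

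\begin{lem} \label{lem:Gp}
One has $G_p\in\Sol'$, and $\sigma(G_p,v) = v(p)$ for $v\in\Sol^\infty$. Every $u\in\Sol'$ supported in $J(p)$ is a multiple of $G_p$.
\end{lem}
\begin{proof}
On Cauchy data, $\partial_t$ acts by
\[
\mathcal{A}(u_0,u_1) = \big(u_1,\, -\kappa^{-1}(Bu_1 - \Delta_hu_0 + Vu_0)\big).
\]
Using a properly supported parametrix for $-\Delta_h+V$, any datum in $H^{s+1}\times H^s$ with compact support in $X$ can be written as $\mathcal{A}w'+w''$, where $w',w''\in H^{s+2}\times H^{s+1}$ have compact support in $X$. Apply this $k_0$ times to $(0,\kappa^{-1}\delta_{z(p)})$ at time $t(p)$. The result is an element $G\in\Sol'$ with these data, and $\sigma(G,v)=v(p)$ for $v \in \Sol^\infty$. Taking $v=E\psi$ and using \eqref{eq:sigma} shows that $G=G_p$.

If $u\in\Sol'$ is supported in $J(p)$, then its data at time $t(p)$ are supported at $z(p)$. Since $k_0-1\leq n/2$, the only such data in $H^{1-k_0}\times H^{-k_0}$ are multiples of $(0,\delta_{z(p)})$. By interior uniqueness for the Cauchy problem, some $u-cG_p$ vanishes for $t$ near $t(p)$. Its mollifications then vanish identically by Proposition \ref{prop:wellposed}.
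\end{proof}

\section{Unique continuation}

\subsection{A Carleman estimate at the boundary}

Consider an operator
\[
Q = -\partial_x^2 - \sum_{i,j=1}^n a^{ij}(x,\zeta)\partial_{\zeta_i}\partial_{\zeta_j}
\]
near the origin of $[0,\infty)\times\RR^n$. The coefficients are smooth and complex valued, and the real part of $(a^{ij})$ is positive definite. The weight is
\[
\varphi = -N\log x - \lambda(x^{1/2}+|\zeta|^2).
\]
The logarithm absorbs critically singular lower order terms. The square root keeps the weight uniformly convex on each dyadic scale in $x$.

\begin{prop} \label{prop:carleman}
There exist $\delta,C,N_0>0$ such that
\begin{equation} \label{eq:carleman}
N^3\|e^\varphi x^{-2}v\|^2_{L^2} + N\|e^\varphi x^{-1}\nabla v\|^2_{L^2} \leq C\|e^\varphi Qv\|^2_{L^2}
\end{equation}
for all $N\geq N_0$, $\lambda\geq0$ and $v\in C_c^\infty(\{0<x<\delta,\ |\zeta|<\delta\})$.
\end{prop}
\begin{proof}
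First suppose that $v$ is supported in a box
\[
(x,\zeta) = (\ell\hat x,\ \zeta_0+\ell\hat\zeta), \qquad (\hat x,\hat\zeta)\in[\tfrac12,2]\times[-1,1]^n.
\]
Set $\mu = N+\lambda\ell^{1/2}$ and $\theta = N/\mu\in[0,1]$. Up to an additive constant, $\varphi=\mu\hat\varphi$, where
\[
\hat\varphi = -\theta\log\hat x - (1-\theta)\hat x^{1/2} - (1-\theta)\ell^{1/2}\big(2\zeta_0\cdot\hat\zeta+\ell|\hat\zeta|^2\big).
\]
In the new variables, $\hat Q = \mu^{-2}e^{\mu\hat\varphi}\ell^2Qe^{-\mu\hat\varphi}$ is a semiclassical differential operator with small parameter $\mu^{-1}$. Its coefficients are bounded in $C^\infty$, and depend continuously on $(\theta,\zeta_0,\ell)$ down to $\ell=0$. Let $q$ be its principal symbol.

When $\ell=0$, the weight depends only on $\hat x$, and $\hat\varphi'\leq-c$, $\hat\varphi''\geq c$ uniformly in $\theta$. In that case
\[
q = (\xi+i\hat\varphi')^2 + \sum a^{ij}(0,\zeta_0)\eta_i\eta_j, \qquad i^{-1}\{\bar q,q\} = 8\hat\varphi''\,|\xi+i\hat\varphi'|^2.
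\]
The bracket is bounded below by a positive constant, and $q$ is elliptic for large $(\xi,\eta)$. Hence
\[
|q|^2 + i^{-1}\{\bar q,q\} \geq c(1+|\xi|+|\eta|)^4
\]
near the box. By compactness, this persists for small $\ell$. The left hand side is the principal symbol of $\hat Q^*\hat Q+\mu[\hat Q^*,\hat Q]$. For $\mu\geq N_0$ and $\hat v=e^{\mu\hat\varphi}v$, G\r{a}rding's inequality gives
\[
(1+\mu)\|\hat Q\hat v\|^2 \geq \big\langle(\hat Q^*\hat Q+\mu[\hat Q^*,\hat Q])\hat v,\hat v\big\rangle \geq c\big(\|\hat v\|^2+\mu^{-2}\|\nabla\hat v\|^2\big),
\]
with uniform constants. Since $\mu\geq N$, undoing the dilation yields \eqref{eq:carleman} on the box.

In general, take a partition of unity subordinate to the boxes with $\ell=2^{-i}$ and $\zeta_0\in\ell\mathbb{Z}^n$, whose derivatives of order $j$ are $O(x^{-j})$. The boxes have bounded overlap. The commutators with $Q$ therefore contribute at most $C(\|e^\varphi x^{-2}v\|^2+\|e^\varphi x^{-1}\nabla v\|^2)$, which is absorbed after increasing $N_0$.
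\end{proof}

\subsection{Local uniqueness} \label{subsect:localUC}

\begin{lem} \label{lem:flat}
Let $P'$ differ from \eqref{eq:normalform} by first order terms with coefficients $O(x^{-1})$ and a potential which is $O(x^{-2})$, all independent of $t$. Every neighborhood $\mathcal N$ of a boundary point contains a neighborhood $\mathcal N'$ with the following property. If $u \in C^\infty(\mathcal N)$ vanishes to infinite order at $x=0$ and $P'u=0$, then $u=0$ on $\mathcal N'$.
\end{lem}
\begin{proof}
Place the point at the origin. Choose $T$ such that $\mathcal N$ contains a box with time interval $[-3T,3T]$, and let $\chi_0\in C_c^\infty(-3T,3T)$ equal one on $[-2T,2T]$. For $|t|\leq T$, set
\[
u_\mu(t+is,x,y) = \Big(\frac{\mu}{2\pi}\Big)^{1/2}\int e^{-\mu(t+is-t')^2/2}\chi_0(t')u(t',x,y)\,dt'.
\]
This transform turns $\partial_t$ into $-i\partial_s$. For fixed $t$ it therefore takes $P'$ to an operator $Q'$ in $x$ and $\zeta=(s,y)$, with principal part
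\[
-\partial_x^2 - \kappa\partial_s^2 - 2iA^j\partial_{y_j}\partial_s - h^{jk}\partial_{y_j}\partial_{y_k}.
\]
Proposition \ref{prop:carleman} applies to this principal part. Fix $N$ so large that the lower order terms of $Q'$ are absorbed. By approximation, the estimate holds for functions which vanish to infinite order at $x=0$ and are otherwise supported as before.

Write $\varphi_0=x^{1/2}+|\zeta|^2$, and fix a small $\varepsilon$ with $7\varepsilon<T^2$. Let $\chi_1(x,\zeta)$ equal one on $\{\varphi_0\leq2\varepsilon\}$ and be supported in $\{\varphi_0<3\varepsilon\}$. The function $Q'u_\mu$ is the transform of $[P',\chi_0]u$, which is supported where $|t-t'|\geq T$. Since $u$ vanishes to infinite order,
\begin{align*}
\|x^{-N}\chi_1Q'u_\mu\|_{L^2} &\leq C_u\,\mu^{1/2}e^{-\mu(T^2-3\varepsilon)/2}, \\
\|x^{-N}[Q',\chi_1]u_\mu\|_{L^2} &\leq C_u\,\mu^{1/2}e^{3\varepsilon\mu/2}.
\end{align*}
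The commutator is supported in $\{\varphi_0\geq2\varepsilon\}$. Applying \eqref{eq:carleman} to $\chi_1u_\mu$ with $\lambda=2\mu$ gives
\[
\|u_\mu\|_{L^2(\{\varphi_0<\varepsilon\})} \leq C_u\,\mu^{1/2}\big(e^{-\mu(T^2-7\varepsilon)/2}+e^{-\varepsilon\mu/2}\big),
\]
which tends to zero uniformly for $|t|\leq T$. Now $u_\mu$ is holomorphic in $t+is$. By the mean value inequality, its restriction to $s=0$ tends to zero in $L^2$ on
\[
\mathcal N'=\{|t|<T/2,\ x^{1/2}+|y|^2<\varepsilon/2\}.
\]
On the other hand, this restriction converges to $u$.
\end{proof}

\begin{prop} \label{prop:localUC}
Let $u$ be a distributional solution on $M$ such that every $\omega*u$ is normalizable. Let $O$ be a neighborhood of a point $p$ in $\partial M$. If $\gamma(\omega*u)=0$ on $O$ for all $\omega$ supported sufficiently near $0$, then $u$ vanishes near $p$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:trace} and \ref{lem:flat}, $\omega*u$ vanishes on a neighborhood of $p$ which is independent of $\omega$. Let $\omega$ tend to the delta function.
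\end{proof}

This applies to normalizable solutions and to elements of $\Sol'$, whenever $\gamma u=0$ near $p$.

\subsection{The timelike envelope}

The following form of Tataru's theorem is needed \cite{tataru,hormander,RZ}. Suppose that a second order operator has smooth real coefficients independent of $t$, and is elliptic on the covectors annihilating $\partial_t$. If a smooth solution vanishes on one side of a smooth noncharacteristic hypersurface near a point, then it vanishes near that point. This applies to $P$ on $M$.

\begin{lem} \label{lem:tube}
Let $u$ be a distributional solution on an open subset of $M$. Let $c_s$, $s\in[0,1]$, be a smooth family of compact timelike curves in that set. If $\supp u$ misses $c_0$ and all the endpoints, then it misses every $c_s$.
\end{lem}
\begin{proof}
Thicken the curves to the closed tubes $T_s=\{(t,z):\dist_h(z,c_s(t))\leq\varepsilon\}$. For small $\varepsilon$ their lateral boundaries are timelike, and $\supp u$ misses $T_0$ and the ends of all the tubes. This remains true for $\omega*u$ when $\omega$ has small support, so $u$ may be assumed smooth. If there were a first $s$ for which $T_s$ meets $\supp u$, the contact would occur only on the lateral boundary. This contradicts Tataru's theorem.
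\end{proof}

\begin{theo} \label{theo:UC}
Let $g$ be a stationary aAdS metric and $\nu>0$. Let $u$ be a normalizable solution of $Pu=0$ on $\OM$, and suppose that $\gamma u=0$ on an open set $O\subseteq\RR\times\partial X$. Then $u$ vanishes on a neighborhood of $O\cup\env(O)$. In particular, the following hold for any nonempty open $\Gamma\subseteq\partial X$.
\begin{enumerate} \itemsep4pt
\item If $O=\RR\times\Gamma$, then $u=0$.
\item If $A=0$ and $O=(a,b)\times\Gamma$, then $u$ vanishes on the causal wedge
\[
\{a+\dist_h(z,\Gamma)<t<b-\dist_h(z,\Gamma)\}.
\]
\end{enumerate}
\end{theo}
\begin{proof}
By Proposition \ref{prop:localUC}, $u$ vanishes near $O$. Given $q\in\env(O)$, consider the corresponding family of curves. Push it into $M$ by the flow of an inward pointing vector field on $\OX$ which vanishes at $z(q)$. After a short time the curves are still timelike, and the initial curve and the endpoints still miss $\supp u$. Lemma \ref{lem:tube} gives $q\notin\supp u$. The last two statements follow from Lemma \ref{lem:envelope}(1).
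\end{proof}

\begin{rem}
In (2), the depth $(b-a)/2$ reached at time $(a+b)/2$ is optimal. By finite speed of propagation, data supported farther from $\Gamma$ produce no boundary value on $O$.
\end{rem}

\subsection{Two consequences}

\begin{lem} \label{lem:density}
Let $O$ be a relatively compact open subset of $\RR\times\partial X$ or of $M$. Suppose that $\psi\in L^2(M)$ has compact support in $\OM$ and vanishes outside $\env(O)$. Then $E\psi$ is a limit, in some $\Sol_K$, of solutions $u^f$ (respectively $Ef$) with $f\in C_c^\infty(O)$.
\end{lem}
\begin{proof}
All these solutions lie in one $\Sol_K$. Let $u_0\in\Sol_K$ be orthogonal to each $u^f$ (respectively $Ef$). Define $v\in L^2_{\mathrm{loc}}(\OM)$ by
\[
\langle v,\psi'\rangle_M=(u_0,E\psi')_{H^1\times L^2}.
\]
Then $Pv=0$, because $EP=0$ on $C_c^\infty(M)$. In the interior case, $v=0$ on $O$ by definition.

In the boundary case, \eqref{eq:Ebound} and duality show that every $\omega*v$ is normalizable. The map $f\mapsto\psi_f$ commutes with convolution in time. Thus \eqref{eq:green} gives $\gamma(\omega*v)=0$ on any $O'\Subset O$ when $\omega$ has small support. By Proposition \ref{prop:localUC}, $v=0$ near $O$.

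In either case $v=0$ on $\env(O)$, as in the proof of Theorem \ref{theo:UC}. Hence $u_0$ is orthogonal to $E\psi$.
\end{proof}

\begin{lem} \label{lem:front}
Let $p\in M$. The support of $G_p$ contains $(\tau^\pm(p,z),z)$ for each $z\in X$. The support of $\gamma G_p$ contains $(\tau^\pm(p,y),y)$ for each $y\in\partial X$.
\end{lem}
\begin{proof}
Let $p=(0,z_0)$, and suppose that $G_p$ vanishes near $(d(z_0,z),z)$ for some $z\neq z_0$. The distribution $u=1_{t>0}G_p$ is a solution on $\RR\times(X\setminus\{z_0\})$. For some $\varepsilon>0$, it vanishes near $(-\infty,d(z_0,z)+2\varepsilon]\times\{z\}$.

Since $n\geq2$, each $z'\neq z_0$ near $z_0$ can be joined to $z$ by a path in $X\setminus\{z_0\}$ of $F$-length less than $d(z_0,z)+\varepsilon$. Lemmas \ref{lem:envelope}(1) and \ref{lem:tube} show that $u$ vanishes near $(t,z')$ for $t<\varepsilon$. Thus for small $t>0$, $G_p$ is supported on the line $z=z_0$. Its mollifications in time are smooth, so they vanish on a time slab, and hence identically. This is impossible because $G_p\neq0$.

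The past is treated in the same way, and the case $z=z_0$ follows since supports are closed. The statement about $\gamma G_p$ now follows from Proposition \ref{prop:localUC}.
\end{proof}

\section{The inverse problem} \label{sect:inverse}

Fix $n$ and $\nu>0$, and let $(M_j,g_j)$, $j=1,2$, be stationary aAdS spacetimes. Objects associated with $M_j$ carry the subscript $j$. Let $\Gamma$ be a nonempty connected manifold, identified with an open subset of each $\partial X_j$.

\begin{defi} \label{defi:samedata}
The two spacetimes have the \emph{same data on} $\Gamma$ if $\bar g_1$ and $\bar g_2$ induce the same metric on $\RR\times\Gamma$, and
\[
\Lambda_1f=\Lambda_2f \ \text{ on } (0,\infty)\times\Gamma \quad\text{for all } f\in C_c^\infty((-\infty,0)\times\Gamma).
\]
\end{defi}

This is assumed throughout the section.

\subsection{Identification of the solution spaces} \label{subsect:transfer}

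\begin{lem} \label{lem:contact}
For each $f\in C_c^\infty(\RR\times\Gamma)$, one has $\gamma u_1^f=\gamma u_2^f$ on $\RR\times\Gamma$.
\end{lem}
\begin{proof}
The operator $Df=(\gamma u_1^f-\gamma u_2^f)|_{\RR\times\Gamma}$ commutes with time translations, and it is antisymmetric by \eqref{eq:duality}. By hypothesis, its kernel therefore vanishes for $t\neq t'$. Since $\supp u_j^f\subseteq J(\supp f)$, the kernel also vanishes near points with $t=t'$ and $y\neq y'$. Thus $D$ does not increase supports.

Fix $\omega,\omega'\in C_c^\infty(\RR)$ and consider
\[
f_0\mapsto\big(\omega*D(\omega'\otimes f_0)\big)\big|_{t=0}, \qquad f_0\in C_c^\infty(\Gamma).
\]
This map takes values in smooth functions and does not increase supports, so it is locally a differential operator. By \eqref{eq:Ebound} and Lemma \ref{lem:trace}(2), it is locally bounded from one fixed $C^{k}$ into every $C^{k'}$. Such a differential operator is zero. Since $\omega,\omega'$ are arbitrary, $D=0$.
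\end{proof}

\begin{prop} \label{prop:U}
There is a unique linear bijection $U:\Sol_1\to\Sol_2$ such that $\gamma Uu=\gamma u$ on $\RR\times\Gamma$. It preserves $\sigma$, commutes with translation and convolution in time, and maps each $\Sol_{1,K}$ boundedly into some $\Sol_{2,K'}$.
\end{prop}
\begin{proof}
By Theorem \ref{theo:UC}, an element of $\Sol_j$ is determined by its trace on $\RR\times\Gamma$. This gives uniqueness and the commutation properties. Lemma \ref{lem:contact}, \eqref{eq:duality} and \eqref{eq:sigma} imply
\[
\sigma_1(u_1^f,u_1^{f'})=\sigma_2(u_2^f,u_2^{f'}), \qquad \mathcal{E}_1(u_1^f)=\mathcal{E}_2(u_2^f).
\]
Fix an open set $O\Subset\RR\times\Gamma$. For $f\in C_c^\infty(O)$ the data of $u_j^f$ are supported in fixed compact sets, so the equality of energies gives
\[
\|u_2^f\|^2\leq C\|u_1^f\|^2+C\|u_2^f(0)\|^2_{L^2}.
\]
The last term can be removed. Otherwise there would be $f_i$ with $\|u_2^{f_i}\|=1$ and $\|u_1^{f_i}\|\to0$. By Rellich's theorem, a subsequence of $u_2^{f_i}$ would converge weakly to some $v\neq0$. But then $\sigma_2(u_2^f,v)=0$ for all $f\in C_c^\infty(\RR\times\Gamma)$, and so $v=0$ by \eqref{eq:duality} and Theorem \ref{theo:UC}.

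Thus $u_1^f\mapsto u_2^f$ extends to the closure of $\{u_1^f:f\in C_c^\infty(O)\}$, preserving $\sigma$ and the trace on $\RR\times\Gamma$. By \eqref{eq:cut} and Lemmas \ref{lem:envelope}(1) and \ref{lem:density}, this closure contains any given $\Sol_{1,K}$ when $O$ is long enough in time. Exchanging the two spacetimes gives the inverse.
\end{proof}

Since $U$ commutes with convolution, it restricts to a bijection $\Sol_1^\infty\to\Sol_2^\infty$. It extends to a bijection $\Sol_1'\to\Sol_2'$ by $U\sum\partial_t^iv_i=\sum\partial_t^iUv_i$. The extension still preserves $\sigma$ and the trace on $\RR\times\Gamma$. The remaining task is to show that $U$ is induced by a map of points.

\subsection{Transfer of point sources}

A map is called equivariant if it commutes with time translations.

\begin{defi}
Let $Y\subseteq X_1$ be open and connected. An \emph{intertwiner} on $Y$ is an equivariant isometric embedding $\Phi:(\RR\times Y,\bar g_1)\to(M_2,\bar g_2)$ such that, for some constant $c\neq0$,
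\begin{equation} \label{eq:intertwine}
u=c\,(Uu)\circ\Phi \ \text{ on } \RR\times Y \quad\text{for all } u\in\Sol_1^\infty.
\end{equation}
\end{defi}

By mollification, \eqref{eq:intertwine} also holds on $\Sol_1'$. Since $U$ preserves $\sigma$, it follows from \eqref{eq:sigma} and Lemma \ref{lem:Gp} that
\begin{equation} \label{eq:intertwinesources}
UE_1f=cE_2(f\circ\Phi^{-1}), \qquad UG_p=cG_{\Phi(p)}
\end{equation}
for $f\in C_c^\infty(\RR\times Y)$ and $p\in\RR\times Y$.

Two situations will be treated together. In each, a cylinder $\RR\times Y$ is embedded equivariantly in both $\OM_1$ and $\OM_2$, with the same induced metric.
\begin{enumerate} \itemsep4pt
\item[(I)] $Y=\Gamma$, and the embeddings are the inclusions.
\item[(II)] $Y\subseteq X_1$ is open, and the embeddings are the inclusion and an intertwiner.
\end{enumerate}
The cylinder is identified with its images. For $y\in Y$, the arrival times $\tau_j^\pm(\cdot,y)$ are measured in the time coordinate of the cylinder. In case (II) this adds a smooth function of $y$ to $\tau_2^\pm$, which does not affect Lemma \ref{lem:radar}. In both cases $U$ has the following two properties.
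\begin{enumerate} \itemsep4pt
\item[(a)] If $u\in\Sol_1'$ vanishes near a point of $\RR\times Y$, then so does $Uu$.
\item[(b)] If $O\Subset\RR\times Y$ is open and $\psi\in L^2$ has compact support in $\env_1(O)$, then $\supp UE_1\psi\subseteq J_2(\overline O)$.
\end{enumerate}
Indeed, (a) follows from Proposition \ref{prop:localUC} or from \eqref{eq:intertwine}. Property (b) follows from Lemma \ref{lem:density} and the continuity of $U$, together with $Uu_1^f=u_2^f$ or \eqref{eq:intertwinesources}.

\begin{lem} \label{lem:point}
Fix $y\in Y$, and let $p\in M_1$ satisfy the following condition.
\begin{enumerate} \itemsep4pt
\item[(I)] In boundary normal coordinates centered at $y$, one has $|z(p)-(r,0)|<r^2$, where $r>0$ is sufficiently small.
\item[(II)] One has $0<R_1(y,z(p))<r_0$, where $r_0$ depends only on compact subsets of $X_1$ and $X_2$ containing the two images of $y$.
\end{enumerate}
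Then there exist $p'\in\mathcal U_2$ and $c\neq0$ such that $\Theta_2^-(p')=\Theta_1^-(p)$ and $UG_p=cG_{p'}$.
\end{lem}
\begin{proof}
Let $u=UG_p$, and set $a=\tau_1^-(p,y)$, $b=\tau_1^+(p,y)$. On $\OM_2$ define
\[
\alpha=\tau_2^-(\cdot,y)-a, \qquad \beta=\tau_2^+(\cdot,y)-b, \qquad \Sigma=\{\alpha=\beta=0\}.
\]
Thus $\{\alpha>0>\beta\}$ is the diamond with tips $(a,y)$ and $(b,y)$, and $\Sigma$ is its edge. The aim is to show that $\supp u$ meets $\Sigma$ in a single point.

\emph{Step 1: an upper bound for the support.} Let $O \Subset \RR\times Y$ be a neighborhood of $[a,b]\times\{y\}$. By Lemma \ref{lem:envelope}(2), $\env_1(O)$ contains a neighborhood of $p$. Apply \eqref{eq:cut} with a cutoff $\chi(t)$ which varies only near $t(p)$. If $\omega$ has small support, this writes $\omega*G_p=E_1\psi$ with $\psi$ supported in $\env_1(O)$. Now use (b), let $\omega$ tend to the delta function, and shrink $O$. The result is
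\begin{equation} \label{eq:upper}
\supp u\subseteq\{\alpha\geq0\}\cup\{\beta\leq0\}.
\end{equation}

\emph{Step 2: a region where $u$ vanishes.} Let $Y_0$ be a coordinate ball about $y$. For $y_\pm\in Y_0$, consider the straight segment in $\RR\times Y_0$ from $(\tau_1^-(p,y_-),y_-)$ to $(\tau_1^+(p,y_+),y_+)$. Choose $Y_0$ so small that all these segments satisfy $F\leq1/2$ in both spacetimes. In case (I) one may take $Y_0=\{|y'|<\varepsilon r\}$, with $\varepsilon>0$ independent of $r$.

Each segment is timelike, so its interior is spacelike to $p$. Hence $G_p$ vanishes near its interior, and by (a) so does $u$. Lemmas \ref{lem:envelope}(2) and \ref{lem:tube}, used as in the proof of Theorem \ref{theo:UC}, give
\begin{equation} \label{eq:lower}
u=0 \ \text{ on } \Omega^-\cap\Omega^+,
\end{equation}
where $\Omega^\pm$ are the open sets
\[
\Omega^\pm=\{q\in\OM_2:\pm\tau_2^\pm(q,y')<\pm\tau_1^\pm(p,y') \text{ for some } y'\in Y_0\}.
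\]
Note that $\Omega^-\supseteq\{\alpha>0\}$ and $\Omega^+\supseteq\{\beta<0\}$. Together with \eqref{eq:upper}, this implies
\begin{equation} \label{eq:wedges}
\supp u\subseteq\{\alpha,\beta\geq0\}\cup\{\alpha,\beta\leq0\}.
\end{equation}

\emph{Step 3: each set $K^\pm=\Sigma\setminus\Omega^\pm$ has at most one point.} First it is shown that $K^\pm\subseteq\mathcal U_2$. In case (II) this is clear, because $R_2(y,\cdot)=b-a$ on $\Sigma$.

In case (I), use boundary normal coordinates on each $\OX_j$ which agree on $\Gamma$, and put $\tilde t=t+A_j(0)\cdot z$. For $z(q)$ and $y'$ of size $O(r)$,
\[
\tau_j^\pm(q,y')+A_j(0)\cdot y'=\tilde t(q)\pm|z(q)-y'|+O(r^2),
\]
and $A_j(0)\cdot y'$ does not depend on $j$. Thus $q\in\Sigma$ implies $\tilde t(q)=\tilde t(p)+O(r^2)$ and $|z(q)|=r+O(r^2)$. If $q\in K^\pm$, then in addition
\[
|z(q)-y'|\geq|z(p)-y'|-O(r^2) \quad\text{for } |y'|<\varepsilon r.
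\]
Squaring gives $z(q)\cdot y'\leq O(r^3)$ for all such $y'$. The tangential part of $z(q)$ is therefore $O(r^2)$, and $q\in\mathcal U_2$ for small $r$.

In either case, if $q\in K^\pm$, then $\tau_2^\pm(q,\cdot)-\tau_1^\pm(p,\cdot)$ has a local extremum at $y$. Hence $\Theta_2^\pm(q)=\Theta_1^\pm(p)$, and this determines $q$ by Lemma \ref{lem:radar}.

\emph{Step 4: $\supp u\cap\Sigma\subseteq K^-$.} By \eqref{eq:lower}, it suffices to show that $u$ vanishes near a point $q\in K^+\setminus K^-$. By Lemma \ref{lem:radar}, $\alpha$ and $\beta$ are part of a coordinate system on a box $\mathcal N\subseteq\Omega^-$ centered at $q$. On this box, $u$ vanishes on $\Omega^+\supseteq\{\beta<0\}$. By \eqref{eq:upper}, the support of $u$ in $\mathcal N\cap\{\alpha<0\}$ then lies in the connected hypersurface
\[
H=\mathcal N\cap\{\alpha<0,\ \beta=0\}.
\]
Since $\Sigma\cap\mathcal N$ has dimension $n-1\geq1$, it contains points other than $q$. These lie in the open set $\Omega^+$, so some point of $H$ lies outside $\supp u$. Now $\partial_t$ is transversal to $H$. Sliding a short segment tangent to $\partial_t$ along any path in $H$, Lemma \ref{lem:tube} shows that $\supp u$ misses all of $H$.

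Thus $u=0$ on $\mathcal N\cap\{\alpha+\beta<0\}$. The covectors $d\alpha,d\beta$ are independent and null, and both equal one on $\partial_t$. Hence $\{\alpha+\beta=0\}$ is spacelike, and $u=0$ near $q$ by local uniqueness for the Cauchy problem.

\emph{Step 5: conclusion.} Let $\mathcal B$ be a small neighborhood of $K^-$, taken empty if $K^-$ is empty. By Step 4, the two parts of $\supp u$ in \eqref{eq:wedges} are disjoint outside $\mathcal B$. On the first part $t$ is bounded below, and on the second it is bounded above. Hence there is a cutoff $\chi$ as in \eqref{eq:cut} with $\supp d\chi\cap\supp u\subseteq\mathcal B$.

For $\omega$ with small support, \eqref{eq:cut} then writes $\omega*u$ as $E_2\psi$ with $\psi$ supported in $\mathcal B$. Passing to the limit and shrinking $\mathcal B$ gives $\supp u\subseteq J(K^-)$. Since $u\neq0$, the set $K^-$ consists of one point $p'$, and Lemma \ref{lem:Gp} completes the proof.
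\end{proof}

\subsection{Construction of intertwiners}

\begin{lem} \label{lem:isometric}
Let $Y\subseteq X_1$ be open and connected, and let $\Phi$ be an equivariant diffeomorphism from $\RR\times Y$ onto an open subset of $M_2$. Suppose that $UG_p=c(p)G_{\Phi(p)}$, with $c(p)\neq0$, for each $p$. Then $\Phi$ is an intertwiner and $\Phi^*V_2=V_1$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:Gp}, $v=c\,(Uv)\circ\Phi$ for all $v\in\Sol_1^\infty$. Since smooth Cauchy data can be prescribed freely, $c$ is smooth and independent of $t$. For the same reason, the $2$-jets of these $v$ at $p$ fill the hyperplane defined by $P_1v(p)=0$.

The operator $c\,(\Phi^*P_2)\,c^{-1}$ annihilates these jets, so it is a pointwise multiple of $P_1$. Thus $\Phi^*\bar g_2$ is conformal to $\bar g_1$. Both metrics give $\partial_t$ unit length, so they are equal and the multiple is one. Comparing first order terms gives $dc=0$, and comparing the potentials gives $\Phi^*V_2=V_1$.
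\end{proof}

\begin{prop} \label{prop:local}
There exists an intertwiner on some nonempty open set. Moreover, the germ at $y$ of any intertwiner extends to an intertwiner on $\{R_1(y,\cdot)<r_0\}$. Here $r_0$ depends only on compact subsets of $X_1$ and $X_2$ containing $y$ and its image.
\end{prop}
\begin{proof}
Consider the equivariant map $(\Theta_2^-)^{-1}\circ\Theta_1^-$ on the open set of points $p$ allowed in Lemma \ref{lem:point}. By Lemma \ref{lem:radar} it is a diffeomorphism onto its image. By Lemmas \ref{lem:point} and \ref{lem:isometric} it is an intertwiner. Case (I) gives the first claim.

In case (II), the given intertwiner is an isometry, so it preserves the radar coordinates of points sufficiently close to $\RR\times\{y\}$. It therefore agrees with the new map there, and together they give the required extension.
\end{proof}

\subsection{Global uniqueness} \label{subsect:global}

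Some care is needed in gluing intertwiners, because solutions need not separate points. On exact AdS, for example, all normalizable solutions are periodic in time for certain masses. Lemma \ref{lem:front} is used to overcome this.

\begin{theo} \label{theo:conformal}
Let $n\geq2$ and $\nu>0$. Suppose that two stationary aAdS spacetimes have the same data on a nonempty connected open set $\Gamma$, in the sense of Definition \ref{defi:samedata}. Then there is an equivariant diffeomorphism $\Phi:\OM_1\to\OM_2$, equal to the identity on $\RR\times\Gamma$, such that
\[
\Phi^*\bar g_2=\bar g_1, \qquad \Phi^*V_2=V_1.
\]
\end{theo}
\begin{proof}
Let $W$ be a connected component of the space of germs of intertwiners at points of $X_1$. This space is nonempty by Proposition \ref{prop:local}. Since an isometry on a connected set is determined by one germ, $W$ is a Hausdorff manifold of dimension $n$. Projection and evaluation give equivariant local diffeomorphisms $\pi_j:\RR\times W\to M_j$ with $\pi_1^*\bar g_1=\pi_2^*\bar g_2$.

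\emph{Step 1: the germs define a single map.} Fix $p\in\RR\times W$. By \eqref{eq:intertwine} and \eqref{eq:intertwinesources}, the set
\[
Z=\pi_j^{-1}(\supp G_{\pi_j(p)})
\]
is the same for $j=1,2$. Let $\mathcal C_j$ be the open set of $q$ for which $\pi_j(q)$ is spacelike to $\pi_j(p)$. It fibers by intervals over the complement of a discrete subset of $W$, so it is connected. It is disjoint from $Z$, and its boundary lies in $Z$ by Lemma \ref{lem:front}. Hence $\mathcal C_1$ and $\mathcal C_2$ are both components of the complement of $Z$. They meet near $p$, so they are equal.

Now $\pi_j(q)=\pi_j(p)$ holds exactly when $q\in\overline{\mathcal C_j}$ and no time translate of $q$ lies in $\mathcal C_j$. Therefore $\pi_1$ and $\pi_2$ have the same fibers, and $\Phi=\pi_2\circ\pi_1^{-1}$ is a well defined intertwiner on an open set $Y\subseteq X_1$. Two points are spacelike in $M_1$ if and only if their images are spacelike in $M_2$.

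Write $\Phi(t,z)=(t+\theta(z),\Phi_0(z))$. The points over $z'$ which are spacelike to $(0,z)$ form an interval of length $R_1(z,z')$, and this interval contains $(0,z')$ when $z'\neq z$. Hence
\begin{equation} \label{eq:lipschitz}
R_2(\Phi_0(z),\Phi_0(z'))=R_1(z,z'), \qquad |\theta(z)-\theta(z')|\leq R_1(z,z').
\end{equation}

\emph{Step 2: $Y=X_1$.} Suppose that $y_i\in Y$ converge to $z\in X_1$. By \eqref{eq:lipschitz} and completeness, $\theta(y_i)$ converges and $\Phi_0(y_i)$ converges to some $z'\in\OX_2$. Elements of $\Sol_2^\infty$ vanish continuously on the boundary. If $z'\in\partial X_2$, then \eqref{eq:intertwine} would force every element of $\Sol_1^\infty$ to vanish at $(0,z)$, which is false. Thus $z'\in X_2$, and Proposition \ref{prop:local} applies at $y_i$ with $r_0$ independent of $i$. The germs of the extension belong to $W$, so $z\in Y$.

Since $X_1$ is connected, $Y=X_1$. The inverse of an intertwiner is an intertwiner for $U^{-1}$, so by symmetry $\Phi$ is onto.

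\emph{Step 3: the boundary.} The isometry $\Phi_0:(X_1,h_1)\to(X_2,h_2)$ extends to the completions $\OX_j$. It preserves normal geodesics and the distance to the boundary, so the extension is smooth in boundary normal coordinates. The function $\theta$ extends smoothly because $d\theta=A_1-\Phi_0^*A_2$.

For $p\in M_1$, the distributions $\gamma G_p$ and $\gamma G_{\Phi(p)}$ have the same support in $\RR\times\Gamma$. Since $\Gamma$ is connected, Lemma \ref{lem:front} shows that the strips
\[
\{\tau_1^-(p,y)<t<\tau_1^+(p,y)\}, \qquad \{\tau_2^-(\Phi(p),y)<t<\tau_2^+(\Phi(p),y)\}
\]
are components of the complement of this support. They are thus equal or disjoint, and the set of $p$ for which they are equal is open and closed.

Choose $W$ to contain the intertwiner constructed in case (I). That intertwiner preserves both arrival times at one point of $\Gamma$, so the set above is nonempty. Hence $\tau_2^\pm(\Phi(p),y)=\tau_1^\pm(p,y)$ for all $p\in M_1$ and $y\in\Gamma$. As $p\to(t,y)$ both arrival times tend to $t$, which forces $\Phi(p)\to(t,y)$. Finally, $\Phi^*V_2=V_1$ by Lemma \ref{lem:isometric}.
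\end{proof}

\subsection{The conformal factor}

It remains to recover $\rho$ from $h$ and $V$. For nonpositive $m^2$, the following growth condition will be used:
\begin{equation} \label{eq:growth}
\int_{\{1<\dist_h(\cdot,\partial X)<s\}}\rho^{1-n}\,d\mathrm{vol}_h=o(s^2), \qquad s\to\infty.
\end{equation}
It is trivial when $\OX$ is compact. For the black hole exteriors mentioned above, the integral grows linearly.

\begin{theo} \label{theo:isometry}
Under the hypotheses of Theorem \ref{theo:conformal}, suppose that one of the following holds.
\begin{enumerate} \itemsep4pt
\item $m^2$ does not belong to the finite set \eqref{eq:exceptional}.
\item $m^2\leq0$, the boundaries $\partial X_j$ are compact, and both spacetimes satisfy \eqref{eq:growth}.
\end{enumerate}
Then $\Phi^*g_2=g_1$.
\end{theo}
\begin{proof}
Identify the two manifolds by $\Phi$, and let $f_j=\rho_j^{(1-n)/2}$. The function $v=f_2/f_1-1$ is smooth on $\OX$ and vanishes on $\partial X$. By \eqref{eq:V}, the equality $V_1=V_2$ reads
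\begin{equation} \label{eq:factoreqn}
f_1^{-2}\operatorname{div}(f_1^2\nabla v)+m^2\rho_1^{-2}(1+v)\big((1+v)^{4/(n-1)}-1\big)=0.
\end{equation}

(1) Suppose that $v=x^kv_k(y)+O(x^{k+1})$ near a boundary point, with $k\geq1$ and $v_k\not\equiv0$. The coefficient of $x^{k-2}$ in \eqref{eq:factoreqn} gives
\[
k(k-n)+4m^2/(n-1)=0.
\]
Since $m^2>-n^2/4$, this forces $k\leq n+1$, contrary to the assumption. Hence $v$ vanishes to infinite order at the boundary.

The last term of \eqref{eq:factoreqn} is $x^{-2}v$ times a smooth function. Regarded as a function on $M$ independent of $t$, $v$ therefore solves an equation of the type in Lemma \ref{lem:flat}, and vanishes on an open set. Interior unique continuation for second order elliptic equations gives $v=0$.

(2) For $\varepsilon>0$, the function $v_\varepsilon=\max(v-\varepsilon,0)$ vanishes near $\partial X$. Since $m^2\leq0$, it satisfies $\operatorname{div}(f_1^2\nabla v_\varepsilon)\geq0$ weakly. As in \cite{karp}, test this inequality with $\chi^2v_\varepsilon$, where $\chi$ decreases linearly from one to zero as $\dist_h(\cdot,\partial X)$ goes from $s$ to $2s$. Since $f_1v_\varepsilon\leq f_2$,
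\[
\int\chi^2f_1^2|\nabla v_\varepsilon|^2\leq4\int|\nabla\chi|^2f_1^2v_\varepsilon^2\leq\frac{4}{s^2}\int_{\{s<\dist_h(\cdot,\partial X)<2s\}}f_2^2.
\]
The right hand side tends to zero by \eqref{eq:growth}. Thus $v_\varepsilon=0$ for every $\varepsilon$, which means that $f_2\leq f_1$. By symmetry, $f_1=f_2$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:wellposed}} \label{appendix}

First work on $\Omega\cap X$, where $\Omega$ is a large relatively compact open subset of $\OX$, with Dirichlet conditions. Equip $H^1_0\times L^2$ with the equivalent norm whose square is the integral of
\[
\mathsf e=\kappa u_t^2+|\TN u|^2+u^2.
\]
By \eqref{eq:factor}, the skew-symmetry of $B$ and the Lax--Milgram theorem, the operator $\mathcal A$ from the proof of Lemma \ref{lem:Gp} is a bounded perturbation of a skew-adjoint operator. It therefore generates a group.

Let $K$ be the support of the data and $\vartheta=\inf_{z\in K}d(z,\cdot)$. Then $|d\vartheta+A|_h\leq1$ almost everywhere. Let $\chi$ be smooth and nondecreasing, with zero set $(-\infty,0]$. Test the equation with $\chi(\vartheta-t)u_t$, at first for data in the domain of $\mathcal A$. Writing $\xi=\TN u-Au_t$, one obtains
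\begin{multline*}
\frac{d}{dt}\int\chi(\vartheta-t)\,\mathsf e=-\int\chi'(\vartheta-t)\big(u_t^2+|\xi|^2+2u_t\langle\xi,d\vartheta+A\rangle+u^2\big)\\
+2\int\chi(\vartheta-t)(1-V_0)uu_t.
\end{multline*}
The first term on the right is nonpositive, and $V_0$ is bounded on $\Omega$. Gr\"onwall's inequality and density show that $u$ is supported in $\{\vartheta\leq t\}$ for $t\geq0$. Negative times are treated by replacing $A$ with $-A$.

On a bounded time interval, the solution is therefore independent of $\Omega$ once $\Omega$ is large. This gives existence and uniqueness on $\OM$. Duhamel's formula gives $E_\pm$, their support properties, and the first bound in \eqref{eq:Ebound}.

With a source $\omega*\psi$, the unweighted energy identity has the extra term $2\int\langle\omega*\psi,u_t\rangle\,dt$. After an integration by parts in $t$, this term is at most $C_\omega\|\psi\|_{L^2(\RR;H^{-1})}\sup_t\|u(t)\|_{H^1}$ on a bounded time interval. This gives the second bound. \qed

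\end{document}
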